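\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gld}{gld}
\DeclareMathOperator{\glr}{glr}
\DeclareMathOperator{\sr}{sr}
\newcommand{\W}{\overline W}
\newcommand{\E}{\mathcal E}

\title[A right ideal that needs three generators]{A Simple Noetherian Domain With a Right Ideal That Needs Three Generators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\emph{Mathematics Subject Classification} (2020). 16P40, 16D30, 16D40, 16S10, 19B10}
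\keywords{Simple noetherian rings, generators of ideals, stable rank, stably free modules}

\begin{document}

\begin{abstract}
For every finite field $k$, we construct a simple, left and right noetherian domain with center $k$ that has a right ideal which cannot be generated by two elements. This disproves the two-generator conjecture for simple noetherian rings. The ring has Krull dimension and global dimension two, while its general linear rank and stable rank are three.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a simple noetherian ring; by noetherian we always mean left and right noetherian. In 1976, Stafford proved that if $R$ has right Krull dimension $n<\infty$, then every right ideal of $R$ is generated by $n+1$ elements \cite[Corollary 1.5]{St1}. Two years later he showed that for the Weyl algebras in characteristic zero, two generators suffice whatever the dimension \cite{St2}. This led to the \emph{two-generator conjecture}, which asserts that every one-sided ideal of every simple noetherian ring is generated by two elements (see \cite{CL}). Bellamy's survey \cite{Bel} describes Stafford's theorems and their influence.

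The conjecture holds in Krull dimension at most one by Stafford's first theorem. Much of the later work concerns differential operators. Coutinho and Holland obtain three generators for differential operators on smooth affine varieties \cite{CH}, Leykin gives an algorithm that finds two generators over a Weyl algebra \cite{Ley}, and Caro and Levcovitz prove the conjecture for differential operators with Laurent series coefficients \cite{CL}. Recently, Albert, Moser, and Philipp proved Stafford's related conjecture that finitely generated torsion modules over the Weyl algebras are cyclic \cite{AMP}. To our knowledge, no simple noetherian ring with a right ideal needing three generators has been found.

One step of our proof resembles the work of Vitas \cite{Vit} on the skew Laurent series ring over a commutative Dedekind domain. He attaches to a right ideal the ideal of its lowest coefficients, and proves that the right ideal is isomorphic to the one extended from it. Noetherianity and the other structural properties are then read off from the base ring. We prove a similar result for certain universal extensions of noncommutative rings. An extension result of this kind turns out to control submodules through infinitely many such extensions, and this gives the following theorem.

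\begin{mainthm}\label{main1}
Let $k$ be a finite field. There exist a simple noetherian domain $R$ with center $k$ and a right ideal $I$ of $R$ such that $I\oplus R^2\cong R^3$ and $I$ cannot be generated by two elements.
\end{mainthm}

The example comes from an embedding theorem for a class of algebras that we call tame (Definition \ref{tame}).

\begin{mainthm}\label{main2}
Every tame $k$-algebra $B$ embeds in a simple noetherian domain $R$ with center $k$, whose left and right Krull dimensions and global dimension are at most two, in such a way that the following holds. If a finitely generated projective $B$-module $E$ cannot be generated by two elements, then neither can $E\otimes_B R$.
\end{mainthm}

Several other ideas enter the proof. Forcing the Ore condition by generic extensions goes back to Cohn and Schofield \cite{CS}, who obtain principal ideal domains. Our normal forms are in the tradition of Lewin \cite{Lew} and Bergman \cite{Ber}, and Lemma \ref{safe} imitates Stallings' proof of Grushko's theorem \cite{Sta}. Condition (T3) below is modeled on Takahasi's finiteness theorem for free groups \cite{Tak}, which has an analogue for free group algebras over finite fields \cite{EPS}. This condition is the reason why $k$ has to be finite, and we do not obtain an example in characteristic zero.

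Our last result gives the right Krull dimension $\kappa(R)$, the global dimension $\gld(R)$, the general linear rank $\glr(R)$, and the stable rank $\sr(R)$ of the example. In particular, Stafford's bound $n+1$ is attained for $n=2$.

\begin{mainthm}\label{main3}
The ring in Theorem \ref{main1} can be chosen so that $\kappa(R)=\gld(R)=2$ and $\glr(R)=\sr(R)=3$. It has a finitely generated torsion module that is not cyclic.
\end{mainthm}

\section{Preliminaries}

Throughout, $k$ is a finite field and the rings we construct are countable $k$-algebras. Modules are right modules unless we say otherwise, and projective modules are finitely generated. We abbreviate finitely generated and finitely presented to f.g.\ and f.p., and write $X^*=\Hom_B(X,B)$. An f.g.\ module $X$ is \emph{torsionless} if it embeds in a free module, and \emph{bound} if $X^*=0$.

Suppose that $B$ has invariant basis number. If $X$ has a finite resolution by f.g.\ stably free modules, then $\chi(X)$ denotes the alternating sum of their ranks. It is additive on short exact sequences. We call a module $G$ \emph{small} if it has such a resolution of length at most two and
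$$\chi(G)=0,\qquad G^*=0,\qquad \Ext^1_B(G,B)=0.$$
One should think of modules of finite length on a smooth affine surface. Extensions of small modules are small. Dualizing the resolution shows that $G^\vee=\Ext^2_B(G,B)$ is a small left module and that $G^{\vee\vee}\cong G$.

\begin{definition}\label{tame}
A countable $k$-algebra $B$ with invariant basis number is \emph{tame} if the following conditions hold for right modules and for left modules.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item Every nonzero projective module is stably free of positive rank.
\item Every torsionless module embeds in a projective module with small cokernel.
\item Every f.p.\ module has only finitely many bound submodules.
\item If a field extension of $k$ of degree $d$ acts by endomorphisms on a projective module $P$, then $d$ divides $\chi(P)$.
\end{enumerate}
\end{definition}

The field $k$ is tame. Conditions (T1) and (T4) are left-right symmetric, by duality of projective modules.

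\begin{lemma}\label{basic}
Assume that \textup{(T1)} and \textup{(T2)} hold for right $B$-modules.
\begin{enumerate}
\item The ring $B$ is a right coherent domain, and f.p.\ modules have projective dimension at most two. Nonzero torsionless modules have $\chi\geq1$.
\item For an f.p.\ module $X$, the function $\chi$ is bounded below on f.g.\ submodules of $X$ and bounded above on f.p.\ quotients of $X$.
\item If an f.p.\ module $X$ has projective dimension at most one, then so do its f.g.\ submodules, and $\Hom(G,X)=0$ for all small $G$.
\item Every f.g.\ submodule of a small module has $\chi\geq0$.
\item Condition \textup{(T2)} holds for left modules.
\end{enumerate}
\end{lemma}

\begin{proof}
If $N\subseteq P$ with $P$ projective and $P/N$ small, then $N$ is f.p.\ of projective dimension at most one, and $\chi(N)=\chi(P)$. For $0\neq a\in B$, the Euler characteristics of $aB$ and of the right annihilator of $a$ add up to $1$, so the annihilator is zero. This proves (a). If $X=Q/N$ with $Q$ projective, then the bounds in (b) are $-\chi(N)$ and $\chi(Q)$. Part (c) follows from (a) and the long exact sequences for $\Ext$.

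(d) Let $Q/N$ be small with $Q$ projective, and let $N\subseteq N_1\subseteq Q$ with $N_1$ f.g. Choose $N_1\subseteq P$ as in (T2). The inclusions $N\to P$ and $N_1\to Q$ extend to maps $Q\to P\to Q$. Their composite is the identity on $N$, and hence on $Q$. Thus $\chi(N_1)=\chi(P)\geq\chi(Q)=\chi(N)$.

(e) A torsionless left module is the image of $\gamma^*$ for a map $\gamma\colon Q\to P$ of free right modules. Let $X$ be the cokernel of $\gamma$, and let $\overline X$ be a torsionless quotient of $X$ with $\chi(\overline X)$ maximal. Every map $X\to B$ factors through $\overline X$, since otherwise the image of $X$ in $\overline X\oplus B$ would have larger $\chi$. Applying (T2) to $\overline X$ gives an exact sequence
$$0\to P_2\to P\to P_0\to G\to0$$
with $P_0,P_2$ projective, $G$ small, and $P_0^*=\overline X^{\,*}=X^*=\ker\gamma^*$. Its dual shows that the image of $\gamma^*$ embeds in $P_2^*$ with cokernel $G^\vee$.
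\end{proof}

Let $B$ be tame. An f.p.\ module is \emph{nonnegative} if all its f.g.\ submodules have $\chi\geq0$, and \emph{negative} if all its nonzero f.p.\ quotients have $\chi<0$. There are no nonzero maps from a negative module to a nonnegative one. Negative modules are bound, and so are nonnegative modules with $\chi=0$. A \emph{point} is a simple f.p.\ module of projective dimension one with $\chi=-1$.

\begin{lemma}\label{points}
Let $B$ be tame and let $X$ be an f.p.\ module.
\begin{enumerate}
\item If $Y$ is f.p.\ and bound, then $\Hom(Y,X)$ is finite.
\item Condition \textup{(T4)} holds with $X$ in place of $P$.
\item If $K$ is a point, then $\End(K)=k$, the dimension $h$ of $\Hom(K,X)$ is finite, and the sum of all images of $K$ in $X$ is isomorphic to $K^h$.
\item There is a $k$-algebra homomorphism from $B$ to a division ring $D$ such that $K\otimes_BD=0$ for every negative $K$.
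\end{enumerate}
\end{lemma}

\begin{proof}
(a) Graphs of maps are bound submodules of $Y\oplus X$.

(b) If $k'$ acts on $X$, then a surjection $Q\to X$ gives an equivariant surjection $k'\otimes_kQ\to X$. Hence $X$ has a projective resolution of length at most two on whose terms $k'$ acts.

(c) By (a), $\End(K)$ is a finite division ring, hence a field, and by (b) its degree divides $-1$. Thus $h$ independent maps give an embedding $K^h\to X$. Lemma \ref{basic}(b) bounds $h$.

(d) Let $\delta(X)$ be the maximum of $\chi$ on the f.p.\ quotients of $X$. Then $\delta(B)=1$, the function $\delta$ is additive on direct sums, and
$$\delta(X_3)\leq\delta(X_2)\leq\delta(X_1)+\delta(X_3)$$
whenever $X_1\to X_2\to X_3\to0$ is exact. By Malcolmson's theorem \cite{Mal}, an integer-valued function with these properties has the form $\dim_D(X\otimes_BD)$ for a division ring $D$ generated by a homomorphic image of $B$. Negative modules have $\delta=0$.
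\end{proof}

We now introduce the extensions. Let $A$ be an $m\times n$ matrix over a tame ring $B$, and let $K$ be the cokernel of $A\colon B^n\to B^m$. For a module $X$, we regard the elements of $X^m$ as rows and write $XA=\{vA\mid v\in X^m\}\subseteq X^n$. Note that
$$\Hom(K,X)=\{v\in X^m\mid vA=0\}.$$

\begin{definition}
Let $U$ be an $n\times q$ matrix of indeterminates that commute with $k$. The extension
$$B'=B\langle U\rangle/(AU=b)$$
is a \emph{right step} at $K$ in each of the following two cases.
\begin{itemize}
\item In a \emph{killing step}, $K$ is negative, $q=m$, and $b$ is the identity matrix.
\item In a \emph{syzygy step}, $K$ is a point, $A\colon B^n\to B^m$ is injective, $q=1$, and $b=0$.
\end{itemize}
A \emph{left step} is a right step over the opposite ring.
\end{definition}

By (T1), every point is presented by an injective matrix. The killing step with $A=(1,0)$ and $K=0$ adjoins one free variable; we call it a \emph{free step}.

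\section{Extension Proposition}

Let $B$ be tame and let $B'$ be a right step. A $B'$-module is the same as a $B$-module $T$ with a $k$-linear map $T^n\to T^q$, $w\mapsto wU$, such that $(vA)U=vb$. We will work with partially defined maps of this kind.

A \emph{seed} is a $B$-module $X$ together with a $k$-subspace $XA\subseteq W\subseteq X^n$ and a linear map $u\colon W\to X^q$ such that $u(vA)=vb$ for all $v\in X^m$. It is \emph{finite} if $X$ is f.p.\ and $\W=W/XA$ is finite-dimensional. Let $M(X)$ be the quotient of $X\otimes_BB'$ by the relations $wU=u(w)$ for $w\in W$. A submodule $N\subseteq X$ is \emph{closed} if $u$ maps $W_N=W\cap N^n$ into $N^q$. In that case $N$, with the subspace $W_N$, and $X/N$, with the image of $W$, are seeds. We write $\W_N=W_N/NA$.

We will see that $X$ embeds in $M(X)$. Thus every submodule $N'\subseteq M(X)$ gives a closed submodule $N'\cap X$, which plays the role of the constant ideal in \cite{Vit}. The goal of this section is the following counterpart of \cite[Proposition 3.1]{Vit}.

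\begin{proposition}\label{ext}
Let $X$ be a finite seed, let $N'\subseteq M(X)$ be an f.g.\ submodule, and let $N=N'\cap X$. Then $N$ is a finite seed, $NB'\cong M(N)$, and $N'/NB'$ has a finite filtration with torsionless factors. In particular, if $N'$ is bound, then $N'=NB'$.
\end{proposition}

A seed can be enlarged without changing $M(X)$. Let $V\subseteq X^n$ be a subspace with $V\cap W=0$, and put
$$F=V\otimes_kB^q,\qquad X^+=X\oplus F,\qquad W^+=W\oplus V\oplus FA.$$
For $w\in V$, let $y_w\in F^q$ be the row $(w\otimes e_1,\dots,w\otimes e_q)$. Extend $u$ by $u(w)=y_w$ for $w\in V$ and $u(vA)=vb$ for $v\in F^m$. This is possible because $\Hom(K,F)=0$. Clearly $M(X^+)=M(X)$. We say that $X^+$ is \emph{grown} from $X$ along $V$. If $\dim V=1$, we say that we \emph{add a leaf}.

\begin{lemma}\label{seeds}
Let $X$ be a seed.
\begin{enumerate}
\item As a $B$-module, $M(X)$ is the direct sum of $X$ and a free module. Every finite subset of $M(X)$ lies in a seed obtained from $X$ by adding finitely many leaves.
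\item If $N\subseteq X$ is closed, then $0\to M(N)\to M(X)\to M(X/N)\to0$ is exact, and $NB'\cap X=N$.
\item There is an exact sequence
$$0\to\W\otimes_kB'^q\xrightarrow{\ \partial\ }X\otimes_BB'\to M(X)\to0,$$
where $\partial(w\otimes e_i)$ is the $i$th entry of $wU-u(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Grow $X$ repeatedly, each time along a full complement of the current $W$. On the union, $u$ is defined everywhere. So the union is a $B'$-module, and it has the universal property of $M(X)$. A finite subset involves only finitely many basis vectors of the spaces $V$, and each of these involves only finitely many earlier ones.

(b) Right exactness follows from the universal property, and the last claim then follows from (a) applied to $X/N$. For injectivity, choose a complement $V_N$ of $W_N$ in $N^n$ and extend it to a complement $V$ of $W$ in $X^n$. Then $F_N=V_N\otimes B^q$ has a free complement in $F$, so $FA\cap F_N^n=F_NA$. It follows that
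$$W^+\cap(N^+)^n=N^n\oplus F_NA.$$
Thus $N^+$ is closed in $X^+$, and the induced seed is the one grown from $N$ along $V_N$. Now repeat and take the union.

(c) Only the injectivity of $\partial$ needs proof. The module $X\otimes B'$ belongs to the seed with subspace $XA$. Grow this seed along a complement $V$ of $XA$ in $W$. As $w$ runs over a basis of $V$, the entries of the rows $y_w-u(w)$ form a basis of a free complement $F_1$ of $X$ in $X^+$. Since $W^+=W\oplus F_1A$, the module $F_1$ is closed, with subspace $F_1A$. By (b), $F_1\otimes B'$ embeds in $X\otimes B'$.
\end{proof}

Taking $X=B$ and $W=BA$, we see that $B\subseteq B'$ and that $B'$ is a free right $B$-module. The proof of (a) also shows that, in a syzygy step,
\begin{equation}\label{kerU}
w\in B'^n\ \text{ and }\ wU=0\quad\Longrightarrow\quad w\in B'A.
\end{equation}

\begin{lemma}\label{tor}
The ring $B'$ has invariant basis number. Let $X$ be an f.p.\ $B$-module.
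\begin{enumerate}
\item If $\Hom(K,X)=0$, then $\Tor_i^B(X,B')=0$ for $i>0$. In a syzygy step, $\Tor_1^B(X,B')\cong\Hom(K,X)\otimes_kB'$ for every $X$.
\item If $X$ is small or torsionless, then so is $X\otimes B'$.
\item In a syzygy step, $K'=K\otimes B'$ is small.
\end{enumerate}
\end{lemma}

\begin{proof}
Over the division ring $D$ of Lemma \ref{points}(d), the matrix $A$ has a right inverse. Hence $B\to D$ extends to $B'$, which gives the first claim.

(a) Write $X=Q/N$ with $Q$ free. Under either hypothesis, $N$ is closed in the seed $Q$ with subspace $QA$, and $\W_N\cong\Hom(K,X)$. By Lemma \ref{seeds}, the kernel of $N\otimes B'\to Q\otimes B'$ is $\W_N\otimes B'^q$. This computes $\Tor_1$. The same computation applied to $N$ shows that $\Tor_2(X,B')=0$.

(b) A small module $G$ is nonnegative, so its resolution remains exact over $B'$. For $i=0,1$ we get $\Ext^i_{B'}(G\otimes B',B')=\Ext^i_B(G,B')=0$, since $B'_B$ is free. The claim for torsionless modules now follows from (T2).

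(c) By (a), there is a resolution $0\to B'\to B'^n\to B'^m\to K'\to0$, so $\chi(K')=0$. Moreover, $K'^*=\Hom_B(K,B')=0$. A map from the image of $A$ to $B'$ gives a row $w$ with $wU=0$, and it extends to $B'^m$ by \eqref{kerU}. Thus $\Ext^1(K',B')=0$.
\end{proof}

\begin{lemma}\label{finite}
In a finite seed $X$, the smallest closed submodule containing a given finite set is a finite seed. Every f.p.\ $B'$-module has the form $M(X)$ for a finite seed $X$.
\end{lemma}

\begin{proof}
Start with the submodule $N$ generated by the given set. As long as there is a $w\in W\cap N^n$ with $u(w)\notin N^q$, add the entries of $u(w)$ to $N$. Consider the image in $\W$ of
$$\{w\in W\cap N^n\mid u(w)\in N^q\}.$$
It can grow only finitely often. When it does not grow, we can subtract an element of this set from $w$ and assume that $w=vA$. Then the step is a killing step and we are adding the entries of $v$. This extends $N$ by a nonzero quotient of $K$, and so it lowers $\chi(N)$. By Lemma \ref{basic}(b), the process stops.

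For the resulting $N$, the kernel of $\W_N\to\W$ is $(N^n\cap XA)/NA$, a quotient of $\Hom(K,X/N)$. This space is zero in a killing step, and finite-dimensional in a syzygy step by Lemma \ref{points}(c). For the last claim, apply what we have proved and Lemma \ref{seeds} to an f.g.\ submodule of $B'^r=M(B^r)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ext}]
Add leaves to obtain $X=X_0\subset\dots\subset X_t$ such that $X_t$ contains generators of $N'$. By Lemmas \ref{seeds} and \ref{finite} and coherence, each $N'\cap X_j$ is a finite seed, and it generates a copy of $M(N'\cap X_j)$. It therefore suffices to treat a single leaf. So let $X^+=X\oplus B^q$ be grown along $kw_0$, and assume that $N'$ is generated by $L=N'\cap X^+$.

If $w_0\in N^n+W$, then $X^+\subseteq X+NB'$, and hence $N'=NB'$. Otherwise $N$ is closed in $X^+$, and $X^+/N$ is obtained from $X/N$ by adding a leaf. We may then assume that $N=0$. The projection $\lambda\colon X^+\to B^q$, which takes the coefficients at the last leaf, identifies $L$ with a submodule $C\subseteq B^q$. The module $C\otimes B'$ is torsionless by Lemma \ref{tor}.

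Every $w\in W_L$ has the form $w_1+cw_0+vA$, where $w_1\in W$, $c\in k$, and $v$ has entries in $B^q$. We have
$$\lambda(w)=vA\qquad\text{and}\qquad\lambda(u(w))=cI_q+vb.$$
In a killing step, $c=0$ therefore implies $w=u(w)A\in LA$.

Suppose that some $w\in W_L$ has $c\neq0$. In a syzygy step this forces $C=B$, so again the elements with $c=0$ lie in $LA$. Thus $\W_L$ is spanned by $w$, and $(\lambda\otimes1)\partial$ is multiplication by $-c$. Hence $\partial$ splits, and $N'$ is a direct summand of $C\otimes B'$.

Suppose now that $c=0$ for all $w\in W_L$. In a killing step we get $N'\cong C\otimes B'$. In a syzygy step, $C$ is closed in the seed $B$ with subspace $BA$, and $\lambda$ identifies $\W_L$ with a subspace of $\W_C$. By Lemma \ref{seeds}, $N'$ maps onto the right ideal $CB'$ with the f.g.\ free kernel $(\W_C/\W_L)\otimes B'$.
\end{proof}

We also need to know what a left step does to right modules. Its relation has the form $UA=b$, where $U$ is $n\times q$ and $A\colon B^m\to B^q$ is injective. Let $J$ be the cokernel of $A$. In this setting, a \emph{seed} is a right module $X$ with a subspace $W\subseteq X^n$ and a linear map $u\colon W\to X^q$ such that $u(w)A=wb$. It is \emph{finite} if $X$ is f.p.\ and $W$ is finite-dimensional. Closed submodules and $M(X)$ are defined as before.

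\begin{lemma}\label{left}
For a left step, every seed $X$ embeds in $M(X)$. Lemma \textup{\ref{seeds}(b)}, Lemma \textup{\ref{finite}}, and Proposition \textup{\ref{ext}} remain true.
\end{lemma}

\begin{proof}
To grow $X$ along $V$, let $X^+$ be the quotient of $X\oplus(V\otimes B^q)$ by the relations $y_wA=wb$ for $w\in V$, and let $W^+=W\oplus V$. Since $A$ is injective, $X\subseteq X^+$ and $X^+/X=V\otimes J$. As before, $M(X)$ is the union of repeated growths, and finite subsets need only finitely many leaves.

In the proof of Lemma \ref{seeds}(b), we now have $N^+\subseteq X^+$ and $N^+\cap X=N$, so $W^+\cap(N^+)^n=N^n$, as required. The process in Lemma \ref{finite} stops because $W$ is finite-dimensional.

In the proof of Proposition \ref{ext}, we reduce in the same way to one leaf and $L\cap X=0$. Then $L$ embeds in $J$, and $W_L=0$ because $W^+\subseteq X^n$. Since $B'$ is a free left $B$-module, $N'=L\otimes B'$ embeds in $J\otimes B'$. In a killing step, $J\otimes B'$ is projective. In a syzygy step, it embeds in $B'$ via $U$, by the left version of \eqref{kerU}.
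\end{proof}

\section{The extended ring is tame}

The extension proposition allows us to repeat the steps.

\begin{theorem}\label{step}
A ring obtained from a tame ring by a right or left step is tame.
\end{theorem}

\begin{proof}
By symmetry, we may assume that $B'$ is a right step. Let $N'$ be an f.g.\ submodule of $F'=B'^r$. Add leaves $w_1,\dots,w_t$ to $B^r$ to obtain a seed $X$ that contains generators of $N'$, and let $N=N'\cap X$. Then $X$ is a free $B$-module and $N'=M(N)$. By Lemmas \ref{seeds}(c) and \ref{tor}(a), $N'$ has a finite resolution by stably free modules, and
\begin{equation}\label{chi}
\chi(N')=\chi(N)-q\dim\W_N.
\end{equation}

\emph{Condition} (T2). Let $N_1/N$ be the sum of the images of $K$ in $X/N$. It is $K^s$ for some $s$, with $s=0$ in a killing step. Let $\W_0$ be the kernel of $\W_N\to\W$. Then $\W_0=(N^n\cap N_1A)/NA$. By Lemma \ref{seeds}, applied to the seed $N_1$ with subspace $N_1A$, the kernel of $N\otimes B'\to N_1\otimes B'$ is $\partial(\W_0\otimes B'^q)$.

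Choose $N_1\subseteq P$ with $P$ projective and $G=P/N_1$ small. Then $N_1\otimes B'\subseteq P\otimes B'$, and the inclusion $N_1\to X$ extends to $P\to X$. The map $\partial$ induces
$$(\W_N/\W_0)\otimes B'^q\to P\otimes B'.$$
Its composite with $P\otimes B'\to X\otimes B'$ is the restriction of the map $\partial$ of $X$ to a direct summand. This composite is split injective, because $M(X)=F'$ is free. Hence the displayed map has a projective cokernel $P'$. The module $N'$ embeds in $P'$, and $P'/N'$ has a filtration with factors $K^s\otimes B'$ and $G\otimes B'$. These are small by Lemma \ref{tor}.

\emph{Condition} (T1). Let $N'$ be a nonzero direct summand of $F'$. It is stably free by the first paragraph. Since $X/N$ embeds in a free $B$-module, we have $\W_N\subseteq\W$. Put $e=\dim\W_N$. By \eqref{chi}, we must show that $\chi(N)>qe$, and we may assume that $e>0$.

The leaves form a basis of $\W$. Choose a basis of $\W_N$ in reduced echelon form, represented by
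$$\widehat w_i+v_iA\in N^n,\qquad\widehat w_i=\sum_{l\leq j_i}c_{il}w_l,$$
where $j_1<\dots<j_e$ and $c_{ij_h}=\delta_{ih}$. Let $\lambda\colon X\to(B^q)^e$ take the coefficients at the leaves $j_1,\dots,j_e$, and put $\widehat y_i=u(\widehat w_i)$. Then $\lambda(\widehat y_i)$ is the basis of the $i$th block, while $\lambda(\widehat w_i)$ involves only earlier blocks.

Let $C=(B^q)^e/\lambda(N)$. In a syzygy step, $\widehat y_i\in N$, so $C=0$. In a killing step, $\widehat y_i+v_i\in N^m$, so $\widehat y_iA-\widehat w_i\in N^n$, and $C$ has a filtration by quotients of $K$. In both cases $\chi(C)\leq0$, with equality only if $C=0$. Therefore
$$\chi(N)=\chi(N\cap\ker\lambda)+qe-\chi(C)\geq qe,$$
with equality only if $\lambda$ maps $N$ isomorphically onto $(B^q)^e$. In that case, take $v\in N^m$ with $\lambda(v)=\lambda(v_1)$. Since $\lambda(\widehat w_1)=0$, we get $\widehat w_1+v_1A=vA\in NA$, a contradiction.

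\emph{Condition} (T4). If $k'$ acts on a projective module $N'$, then $N'$ embeds equivariantly in $\Hom_k(k',N')$, and hence in $k'\otimes_kF'$ for a free module $F'$. Use a seed of the form $k'\otimes_kX$ in the first paragraph. Then $k'$ acts on $N$ and on $\W_N$, so the claim follows from \eqref{chi} and Lemma \ref{points}(b).

Together with Lemma \ref{basic}(e), this proves (T1), (T2), and (T4) on both sides.

\emph{Condition} (T3) \emph{for right modules}. Now let $X$ be any finite seed. A bound submodule of $M(X)$ has the form $M(N)$ with $N\subseteq X$ closed and f.g. A map $\theta\colon N\to B$ extends to $M(N)\to B'$ if $\theta(w)U=\theta(u(w))$ for all $w\in W_N$. Every such $\theta$ is therefore zero.

Since $k$ is finite, $\W$ has finitely many subspaces. So it suffices to count those $N$ for which $W_N$ has a given image in $\W$. Fix $w_1,\dots,w_e\in W$ lifting a basis of this image. For each such $N$, there are rows $v_i$ with $w_i+v_iA\in N^n$.

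In a killing step, $u(w_i)+v_i\in N^m$, so $w_i'=w_i-u(w_i)A$ lies in $N^n$. The rows $w_i'$ span $W_N$ modulo $NA$, and $u(w'_i)=0$. Their entries generate a submodule $H\subseteq N$ that does not depend on $N$. By the remark on $\theta$, the module $N/H$ is bound. By (T3) for $X/H$, there are finitely many $N$.

In a syzygy step, let $H\subseteq N$ be generated by the elements $u(w_i)$. Form $\widetilde X$ by adjoining to $X$ rows $z_1,\dots,z_e$ of new generators with the relations $z_iA=w_i$. Since $A$ is injective, $X\subseteq\widetilde X$. Let $\widetilde N/N\cong K^s$ be the sum of the images of $K$ in $\widetilde X/N$. Then
$$W_N\subseteq N^n\cap\widetilde XA\subseteq\widetilde NA\qquad\text{and}\qquad u(W_N)\subseteq H.$$
Hence every map $\widetilde N/H\to B$ vanishes on $N$, and so it is zero because $K$ is bound. By (T3) for $\widetilde X/H$, there are finitely many $\widetilde N$. For each of them, $N/H$ is an intersection of kernels of maps $\widetilde N/H\to K$. There are finitely many such maps by Lemma \ref{points}(a).

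\emph{Condition} (T3) \emph{for left modules}. Equivalently, we consider right modules and a left step. By Lemma \ref{left}, a bound submodule of $M(X)$ again has the form $M(N)$. There are finitely many possibilities for $W_N\subseteq W$. If $H$ is generated by the entries of $w$ and $u(w)$ for $w\in W_N$, then $N/H$ is a bound submodule of $X/H$, as above.
\end{proof}

\begin{corollary}\label{inert}
Let $B'$ be a step over a tame ring $B$, and let $X$ be an f.p.\ $B$-module. If the step is a right step, assume that $\Hom(K,X)=0$. Then $X$ embeds in $X'=X\otimes B'$, and $\Tor_i^B(X,B')=0$ for $i>0$.

Let $N'\subseteq X'$ be f.g.\ and let $N=N'\cap X$. In a right syzygy step, let $N_1/N\cong K^s$ be the sum of the images of $K$ in $X/N$. In all other steps, let $N_1=N$. Then
$$\chi(N')\geq\chi(N_1),$$
with equality if and only if $N'=NB'$. Equality holds if $N'$ is bound. Except in a right syzygy step, $NB'\cong N\otimes B'$.
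\end{corollary}

\begin{proof}
For a right step, apply Proposition \ref{ext} with $W=XA$. Then $\W_N\cong\Hom(K,X/N)$, so $\chi(NB')=\chi(N_1)$ by Lemmas \ref{seeds}(c) and \ref{tor}(a). For a left step, use $W=0$ and the freeness of $B'$ as a left $B$-module. In both cases, nonzero torsionless $B'$-modules have $\chi\geq1$.
\end{proof}

A \emph{right killing tower} is a finite or infinite chain $B=B_0\subseteq B_1\subseteq\cdots$ of right killing steps, at modules $K_0,K_1,\dots$. We write $B_\infty$ for its union. Left killing towers are defined symmetrically. Note that small modules remain small after a left step, by duality and Lemma \ref{tor}. They also remain small over $B_\infty$, because the resolution and its dual remain exact at every stage.

\begin{lemma}\label{tower}
The union $B_\infty$ of a killing tower over a tame ring is tame. Suppose that $X_j=X\otimes B_j$ satisfies the hypothesis of Corollary \textup{\ref{inert}} for every $j$. Let $N'\subseteq X\otimes B_\infty$ be f.g.\ and let $N=N'\cap X$. Then $\chi(N')\geq\chi(N)$. If equality holds, or if $N'$ is bound, then $N'=NB_\infty\cong N\otimes B_\infty$ and $\chi(N')=\chi(N)$.
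\end{lemma}

\begin{proof}
We first show that for any f.p.\ module $X$, the hypothesis holds for all large $j$. This only concerns right killing steps. Such a step does not decrease $\chi(X)$: if $X=Q/N$ with $Q$ free, then $N\otimes B'$ is torsionless with Euler characteristic $\chi(N)$, so its image in $Q\otimes B'$ has $\chi\leq\chi(N)$. If $K$ has a nonzero image $K_0'$ in $X$, then $X\otimes B'=(X/K_0')\otimes B'$, so $\chi$ increases strictly. As $\chi(X_j)$ is bounded by the number of generators of $X$, this happens only finitely often.

Consequently, a resolution of $X_j$ remains exact over $B_\infty$ for large $j$. Applying this to quotients of free modules, we see that every torsionless $B_\infty$-module is extended from a torsionless $B_j$-module. This gives (T2). Conditions (T1) and (T4) hold since projective modules and actions of finite fields are defined at finite stages.

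Now let $X$ and $N'$ be as in the statement. Applying the first paragraph to $(X\otimes B_\infty)/N'$, we find an $l$ such that $N_l=N'\cap X_l$ is f.g., $N'=N_l\otimes B_\infty$, and $\chi(N')=\chi(N_l)$. A module is bound if its extension to a larger ring is bound. The claims about $N'$ thus follow by applying Corollary \ref{inert} $l$ times. They imply (T3), after replacing $B$ by a suitable $B_j$. We have treated towers on either side, so the conditions hold for left modules as well.
\end{proof}

\section{Constructing the ring}

The syzygy steps will provide the Ore condition, and the killing steps will produce the points they require. We first single out the modules that can be killed without making new projective modules two-generated.

An f.p.\ module over a tame ring is \emph{shallow} if it is nonnegative, or if it has projective dimension at most one and all its f.g.\ submodules have $\chi\geq-1$. It is \emph{deep} if it has no nonzero map to a shallow module.

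Deep modules are negative. Indeed, if some nonzero f.p.\ quotient has $\chi\geq0$, then one with maximal $\chi$ is nonnegative. Moreover, if $Q$ is projective and $N\subseteq Q$ is generated by two elements, then $Q/N$ is shallow: either $N$ is free of rank two, or $\chi(N)\leq1$ and $Q/N$ is nonnegative.

\begin{lemma}\label{safe}
Let $B'$ be a syzygy step or a killing step at a deep module, on either side, and let $E$ be a projective $B$-module. If $E\otimes B'$ is generated by two elements, then so is $E$.
\end{lemma}

\begin{proof}
For a syzygy step, apply the retraction $B'\to B$ given by $U\mapsto0$. A projective module is two-generated if and only if its dual is, so it remains to consider a right killing step.

Consider data of the following kind: projective modules
$$X_j=E\oplus y_1B^m\oplus\dots\oplus y_jB^m\qquad(0\leq j\leq t),$$
where each $y_j$ is a row of $m$ free generators, rows $w_j\in X_{j-1}^n$, and a two-generated submodule $N$ of $X=X_t$. Let $M$ be the quotient of $(X/N)\otimes B'$ by the relations $w_jU=y_j$. By Lemma \ref{seeds}(a), there are such data with $M=0$. Choose them with $t$ minimal.

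Suppose that the rows $w_j$ are linearly dependent modulo $N^n+XA$, say
$$w_j+\sum_{l<j}c_lw_l+vA\in N^n.$$
The module $X/(X_{j-1}+N)$ is shallow, and the image of $v$ in it is annihilated by $A$. Since $K$ is deep, this image is zero. After subtracting an element of $N^m$ from $v$, we may assume that $v\in X_{j-1}^m$. In the presence of the other relations of $M$, the relation $w_jU=y_j$ is now equivalent to
$$y_j=-v-\sum_{l<j}c_ly_l.$$
Eliminating $y_j$ gives data for $M$ with smaller $t$, a contradiction.

Thus the rows $w_j$ are independent modulo $N^n+XA$. Since also $\Hom(K,X/N)=0$, the rules $u(w_j)=y_j$ and $u(vA)=v$ make $X/N$ a seed with $M(X/N)=M=0$. Hence $X=N$, and its quotient $E$ is generated by two elements.
\end{proof}

\begin{lemma}\label{closure}
Every tame ring has a right killing tower at deep modules whose union has no nonzero deep modules. Shallow modules satisfy the hypothesis of Lemma \textup{\ref{tower}} for this tower, and they remain shallow.
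\end{lemma}

\begin{proof}
The second claim holds for every tower at deep modules, by Corollary \ref{inert}, induction, and Lemma \ref{tower}. All rings are countable, so we can arrange that every f.p.\ module $X$ over every $B_j$ is considered at some stage $l\geq j$. If $X\otimes B_l$ is deep, we kill it. Otherwise, we perform a free step. In the latter case, $X\otimes B_l$ has a nonzero map to a shallow module $Y$. Since $Y$ embeds in the shallow module $Y\otimes B_\infty$, the module $X\otimes B_\infty$ is not deep.
\end{proof}

\begin{lemma}\label{ore}
Let $a_1,a_2$ be nonzero elements of a tame ring. After finitely many right syzygy steps and right killing towers at deep modules, they have a nonzero common right multiple.
\end{lemma}

\begin{proof}
Assume that $a_1B\cap a_2B=0$, and let $X=B/(a_1B\oplus a_2B)$. Then $X$ is shallow of projective dimension one, and $\chi(X)=-1$. Its f.g.\ submodules with $\chi=-1$ are bound, since none has $\chi\leq-2$. By (T3), there is a minimal such submodule $Y$. All proper f.g.\ submodules of $Y$ have $\chi\geq0$, and $X/Y$ is nonnegative.

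Let $\mathcal S(Y)$ be the set of f.g.\ submodules $L\subset Y$ such that $\chi(L)=0$ and no small module has a nonzero map to $Y/L$. These submodules are bound, so $\mathcal S(Y)$ is finite. It contains $0$. We will either finish the proof or make $\mathcal S(Y)$ smaller.

First pass to the ring $B_\infty$ of Lemma \ref{closure}. By Lemma \ref{tower}, the modules $Y\otimes B_\infty\subseteq X\otimes B_\infty$ have the same properties as $Y\subseteq X$. Intersection with $Y$ embeds $\mathcal S(Y\otimes B_\infty)$ in $\mathcal S(Y)$, because small modules remain small. So we may assume that $B$ has no nonzero deep modules.

Let $S_0$ be maximal among the f.g.\ submodules of $Y$ with $\chi=0$, and let $K=Y/S_0$. Every nonzero proper f.p.\ quotient of $K$ would have $\chi\leq-2$, and so would be deep. Hence $K$ is simple. As $K$ is not deep, it embeds in a shallow module, and since $\chi(K)=-1$, it is a point. In particular, $S_0\in\mathcal S(Y)$.

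Let $B'$ be the syzygy step at $K$. If $\Hom(K,X)\neq0$, then $\Tor_1^B(X,B')\neq0$, which means that $a_1B'\cap a_2B'\neq0$. Assume that $\Hom(K,X)=0$. We have $Y\otimes B'\subseteq X\otimes B'$, as $X/Y$ is nonnegative. Let $S\subseteq S_0$ be the intersection of the kernels of the finitely many maps $Y\to K$. Then $Y/S\cong K^r$. Put $Y_1=SB'$. By Corollary \ref{inert}, $\chi(Y_1)=-1$.

Let $N'$ be a proper f.g.\ submodule of $Y_1$, and define $N\subseteq N_1\subseteq Y$ as in Corollary \ref{inert}. Then $N\subseteq S$. If $N'\neq NB'$, then $\chi(N')\geq\chi(N_1)+1\geq0$. If $N'=NB'$, then $N\neq S$. In that case $N_1\neq Y$ by the choice of $S$, so $\chi(N')=\chi(N_1)\geq0$. Thus $Y_1$ can take the place of $Y$.

Finally, let $N'\in\mathcal S(Y_1)$. It is bound, so $N'=NB'$ and $\chi(N_1)=0$. The module $(N_1\cap S)/N$ is a sum of copies of $K$ and embeds in $Y_1/N'$. Since $K\otimes B'$ is small, it is zero. Thus $N=N_1\cap S$, and $N_1$ determines $N'$. The module $Y/N_1$ has the submodule $S/N\subseteq Y_1/N'$, with quotient a sum of copies of $K$. Neither receives a nonzero map from a small module, so $N_1\in\mathcal S(Y)$. Also $N_1\neq S_0$, because $N\neq S$. Hence $|\mathcal S(Y_1)|<|\mathcal S(Y)|$.
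\end{proof}

We can now put the steps together.

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{ore}, its left version, and countability, there is a chain of tame rings $B=R_0\subseteq R_1\subseteq\cdots$ whose union $R$ is a left and right Ore domain. Each inclusion is a syzygy step or a killing tower at deep modules, and we include infinitely many free steps. The claim about projective modules follows from Lemma \ref{safe}, since generation by two elements is witnessed at a finite stage of any union.

We next prove that $R$ is right noetherian. Let $\E_j$ be the category of nonnegative $R_j$-modules with $\chi=0$. It is closed under kernels, images, and cokernels, and its subobjects are the f.g.\ submodules with $\chi=0$. These are bound, so every object has finite length in $\E_j$. By Corollary \ref{inert} and Lemma \ref{tower}, extension of scalars is an exact functor $\E_j\to\E_{j+1}$, and every $X\in\E_j$ embeds in $X'=X\otimes R_{j+1}$. The same results show the following.
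\begin{itemize}
\item[$(*)$] Every subobject $N'\subseteq X'$ lies in $N_1\otimes R_{j+1}$ for a subobject $N_1\subseteq X$. Equality holds except possibly in a right syzygy step. In such a step, $N_1$ maps onto $K^s$ for some $s\geq0$, and $(N_1\otimes R_{j+1})/N'\cong K'^s$.
\end{itemize}

A small module has no nonzero map to a point. So $(*)$ shows that a small simple object of $\E_j$ remains small and simple in $\E_{j+1}$. The module $K'$ is also a small simple object, since by Proposition \ref{ext} its subobjects are generated by submodules of $K$. Now let $S$ be a simple object of $\E_j$. By $(*)$ and induction on $l\geq j$, the quotient of $S\otimes R_l$ by any nonzero subobject has only small composition factors in $\E_l$.

Let $0\neq c\in R_j$. Then $R_j/cR_j\in\E_j$, so $R/cR$ has a finite filtration with factors $S\otimes R$, where each $S$ is a simple object of $\E_j$. All subquotients of $R/cR$ are torsion, since $R$ is right Ore. Take $0\neq x\in S\otimes R$. For large $l$, we have $x\in S\otimes R_l$ and $xc'=0$ with $0\neq c'\in R_l$. Then $xR_l$ is an image of $R_l/c'R_l$, and hence a subobject. So $(S\otimes R)/xR$ has a finite filtration with factors $T\otimes R$, where each $T$ is a small simple object of $\E_l$. Applying the same argument to an element of $T\otimes R$ shows that $T\otimes R$ is a simple module.

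Thus every proper quotient of $S\otimes R$ has finite length, and $R/cR$ is noetherian of Krull dimension at most one. As $c$ was arbitrary, $R$ is right noetherian with $\kappa(R)\leq2$. The left side is symmetric. Every $R_j$ has weak global dimension at most two, hence so does $R$, and therefore $\gld(R)\leq2$.

An element of $R_j$ that commutes with the variable of a later free step lies in $k$. So the center of $R$ is $k$. Finally, let $\mathfrak a$ be a proper ideal of $R$, and suppose that $0\neq c\in\mathfrak a$. As above, $R/\mathfrak a=X\otimes R$ for some $l$ and some nonzero quotient $X\in\E_l$ of $R_l/cR_l$. We may assume that $R_l\subseteq R_{l+1}$ is a free step. By the construction in Lemma \ref{seeds}(a), the module $X\otimes R_{l+1}\subseteq R/\mathfrak a$ contains a nonzero free $R_l$-module. This is impossible, as $c$ annihilates $R/\mathfrak a$. Hence $R$ is simple.
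\end{proof}

It remains to find a tame ring with a suitable projective module.

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\Lambda$ be the free algebra on the six entries of a $2\times3$ matrix $A$. It is obtained from $k$ by free steps, so it is tame. We claim that the cokernel of $A$ is negative.

Let $N\subsetneq\Lambda^2$ be an f.g.\ submodule containing the columns of $A$. The leading forms of the elements of $N$ span a graded submodule, which is free on homogeneous elements (see \cite[Chapter 2]{Coh}). Lifts of these elements form a basis of $N$. Choose a nonzero functional on $k^2$ that vanishes on $N\cap k^2$. It sends the columns of $A$ to three linearly independent linear forms. Hence the homogeneous basis has at least three elements of degree one, and $\chi(\Lambda^2/N)<0$.

By Theorem \ref{step}, the ring $B=\Lambda\langle U\rangle/(AU=I_2)$ is tame. Let $E$ be the kernel of $A\colon B^3\to B^2$. The ring $B$ is obtained from $k$ by adjoining a universal idempotent $3\times3$ matrix, and then a universal isomorphism between its image and the free module of rank two. By \cite[Theorems 5.1 and 5.2]{Ber}, its monoid of isomorphism classes of projective modules is the commutative monoid on $[B]$ and $[E]$ with the single relation
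$$[E]+2[B]=3[B].$$
This relation cannot be applied to $2[B]$. Therefore $E$ is not a direct summand of $B^2$, and so it is not generated by two elements.

Let $R$ be given by Theorem \ref{main2}, and let $I=E\otimes_BR$. Then $I\oplus R^2\cong R^3$, and $I$ is not generated by two elements. As $I$ is projective of rank one over an Ore domain, any nonzero map $I\to R$ identifies it with a right ideal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
We keep the above $R$ and $I$. We know that $\kappa(R)\leq2$ and $\gld(R)\leq2$. Since $I$ needs three generators, Stafford's bound gives $\kappa(R)=2$. A hereditary noetherian prime ring has Krull dimension at most one \cite[Corollary 6.2.8]{McR}, so $\gld(R)=2$.

The module $I\oplus R$ is stably free of rank two. It is not free, since its quotient $I$ is not two-generated. Hence $\glr(R)\geq3$. On the other hand,
$$\glr(R)\leq\sr(R)\leq\kappa(R)+1=3$$
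by \cite[Section 11.3 and Corollary 6.7.4]{McR}. Finally, for any nonzero $a\in I$, the torsion module $I/aR$ is not cyclic.
\end{proof}

\end{document}
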